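# A short proof that higher rank groups have fixed points on uniformly convex Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that every affine isometric action of a higher rank group, or of a lattice in such a group, on a super-reflexive Banach space has a fixed point. The same argument works for all local fields and all root systems. First, a group that acts without fixed points also has an action with a harmonic point that is not fixed. Second, the orbit map of a harmonic point is a Poisson transform from $G/Q$ for every proper parabolic subgroup $Q$. In higher rank this forces the orbit map to be constant.

## 1. Introduction

A *higher rank group* is a finite product $\prod_i\mathbf G_i(\mathbb F_i)$, where each $\mathbb F_i$ is a local field and each $\mathbf G_i$ is a connected almost $\mathbb F_i$-simple algebraic group of $\mathbb F_i$-rank at least 2. A Banach space is *super-reflexive* if it has an equivalent uniformly convex norm.

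**Theorem.** *Let $G$ be a higher rank group, or a connected simple Lie group with finite centre and real rank at least 2. Every continuous affine isometric action of $G$, or of a lattice in $G$, on a super-reflexive Banach space has a fixed point.*

### Previous work

Bader, Furman, Gelander and Monod conjectured this statement and proved it for $L^p$-spaces [BFGM, Conjecture 1.6 and Theorem B]. The non-Archimedean case follows from the work of Lafforgue [La1, La2] and Liao [Li] on strong Banach property (T). Oppenheim [Op1] proved Banach property (T) for $\mathrm{SL}_3(\mathbb Z)$ and deduced the Theorem for $\mathrm{SL}_n(\mathbb R)$, $n\ge4$.

De Laat and de la Salle [LS2] proved the real case in general, which completed the Theorem. They reduce to $\mathrm{SL}_3(\mathbb R)$ and $\mathrm{Sp}_4(\mathbb R)$, prove quantitative estimates for products of Gaussian averages on two nilpotent groups, and chain these estimates along paths in graphs of parameters. To my knowledge, [LS2] together with [La1, La2, Li] is the only previous proof of the full statement.

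Later work goes in other directions. Oppenheim [Op2] extends the nilpotent group method to Steinberg groups not of type $C_2$. Yao [Ya] proves strong Banach property (T) for $\mathrm{SL}_3(\mathbb R)$ and spaces of nontrivial type, using oscillatory integrals. The paper [BBBS] treats higher cohomology with $L^p$ coefficients.

### What is new

The new contribution is the proof. Call a point *harmonic* if it is the average of its translates under a fixed probability measure on $G$. There are two steps.

- **Proposition A.** If the fixed point property fails, then some action has a harmonic point that is not fixed. No spectral gap is assumed.
- **Proposition B.** In higher rank, harmonic points are fixed.

The proof uses no analysis on nilpotent groups, no decay estimates, no reduction to rank 2 and no Howe–Moore theorem. It also covers the non-Archimedean case, so strong property (T) is not needed. Its tools are the mean ergodic theorem, one ultrapower, the Peter–Weyl theorem and textbook structure theory. We pass to lattices by the usual induction, as in [BFGM] and [LS2].

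The argument is qualitative. It does not recover the rates of convergence in [LS2], or the results of [La2, Li, Ya] on spaces of nontrivial type.

### Sources of the ideas

For Hilbert spaces, Proposition A goes back to Mok, Korevaar–Schoen and Shalom [Sh]. Our proof is closest to those in [Oz, Appendix A] and [EO], which use the spectral theorem. For uniformly convex spaces with a spectral gap, harmonic points appear in [Ge, MS]. The use of a Gelfand pair to obtain a mean value property follows [BHV, §3.3]. Cornulier and Tessera [CT] combine contracting elements with the mean ergodic theorem to find almost fixed points for solvable groups. The Poisson transform is that of Furstenberg [Fu].

## 2. Harmonic points

Banach spaces are real. From now on, an *action* is a continuous affine isometric action on a uniformly convex Banach space $E$. We write it as
$$g\cdot x=\pi(g)x+b(g),\qquad\text{where}\quad b(gh)=b(g)+\pi(g)b(h).$$
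Let $E^\pi$ be the space of $\pi(G)$-invariant vectors. The action has *no invariant vectors* if $E^\pi=0$. A group has *property* $\mathrm F_{uc}$ if each of its actions has a fixed point.

We use two standard facts.

**(B1)** If $E$ is uniformly convex, then it is reflexive, and its closed subspaces, its quotients, its ultrapowers and the spaces $L^2(\Omega;E)$ are uniformly convex. See [BL] and [Da].

**(B2)** (Mean ergodic theorem [Kr, §2.1].) Let $R$ be a linear operator of norm at most 1 on a reflexive space, with $\ker(1-R)=0$. Then $1-R$ has dense range, and $\frac1n\sum_{j=1}^nR^j\to0$ pointwise, hence uniformly on compact sets.

In Sections 2 and 3, $G$ is any compactly generated, locally compact, second countable group with no nonzero continuous homomorphism to $\mathbb R$. Fix a probability measure $d\mu=\varphi(g)\,dg$, where $dg$ is left Haar measure and $\varphi$ is continuous. We require that the support $S$ of $\mu$ be a compact symmetric neighbourhood of $1$ that generates $G$.

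Given an action, put
$$Ax=\int g\cdot x\,d\mu(g),\qquad Tv=\int\pi(g)v\,d\mu(g).$$
Then $Ax=Tx+A0$ and $\|T\|\le1$. A point $x$ is *harmonic* if $Ax=x$.

**Lemma 1.** *We have $\ker(1-T)=E^\pi$. In particular, an action with no invariant vectors has at most one harmonic point.*

*Proof.* If $Tv=v$, then $v$ is an average of the vectors $\pi(s)v$, $s\in S$, all of norm $\|v\|$. By strict convexity and continuity they all equal $v$. Since $S$ generates $G$, we get $v\in E^\pi$. The converse is clear. The difference of two harmonic points lies in $\ker(1-T)$. ∎

**Lemma 2.** *A point of $E$ is fixed if and only if its image in $E/E^\pi$ is fixed. The action on $E/E^\pi$ has no invariant vectors.*

*Proof.* If $g\cdot x-x\in E^\pi$ for all $g$, then $g\mapsto g\cdot x-x$ is a continuous homomorphism $G\to E$. Its composition with every continuous functional is zero, so $x$ is fixed. This proves the first claim. The second claim is the first one applied to the linear action $\pi$. ∎

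## 3. Producing a harmonic point

**Proposition A.** *If $G$ does not have $\mathrm F_{uc}$, then it has an action with no invariant vectors and with a harmonic point that is not fixed.*

*Proof.* Take an action on $E$ without fixed points. By Lemma 2 we may assume $E^\pi=0$. By Lemma 1 and (B2), the operator $1-T$ has dense range. If it is onto, a solution of $(1-T)x=A0$ is a harmonic point, and we are done.

Suppose it is not onto. Then its range is not closed, so $1-T$ is not bounded below on $E$. Hence it is not bounded below on the dense subspace $(1-T)E$ either. So there are vectors $v_n$ with $\|(1-T)^2v_n\|<\frac1n\|(1-T)v_n\|$.

The seminorm $D(v)=\max_{s\in S}\|\pi(s)v-v\|$ satisfies $\|(1-T)v\|\le D(v)\le2\|v\|$. After rescaling $v_n$ we therefore have
$$D(v_n)=1,\qquad\|(1-T)^2v_n\|\le 1/n.\tag{1}$$
Put $y_n=Tv_n$ and $b_n(g)=\pi(g)y_n-y_n$. We will take a limit of these cocycles.

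*The $b_n$ are equicontinuous.* For $g,g'\in G$,
$$b_n(g)-b_n(g')=\int\big(\varphi(g^{-1}h)-\varphi(g'^{-1}h)\big)\big(\pi(h)v_n-v_n\big)\,dh .$$
If $g,g'\in S^m$, the integrand is supported in $S^{m+1}$, where $\|\pi(h)v_n-v_n\|\le m+1$. Thus
$$\|b_n(g)-b_n(g')\|\le(m+1)\,\|\varphi(g^{-1}\,\cdot)-\varphi(g'^{-1}\,\cdot)\|_{L^1}.$$
This proves equicontinuity. Taking $g'=1$ shows that the sequence $(b_n(g))_n$ is bounded for each $g$.

*The $b_n$ stay away from zero.* The identity $v_n=y_n+(1-T)y_n+(1-T)^2v_n$ and (1) give
$$1\le 3D(y_n)+2/n=3\max_{s\in S}\|b_n(s)\|+2/n.\tag{2}$$

*The limit action.* Let $\omega$ be a free ultrafilter on $\mathbb N$, and let $\pi'$ be the representation induced by $\pi$ on the ultrapower $E_\omega$. Then $b'(g)=(b_n(g))_\omega$ is a cocycle for $\pi'$. It is continuous by equicontinuity. It is nonzero by (2), equicontinuity and the compactness of $S$.

Let $E'$ be the closed linear span of $b'(G)$. The formula $\pi'(g)b'(h)=b'(gh)-b'(g)$ shows that $E'$ is invariant and that $\pi'$ is strongly continuous on $E'$. So $(\pi',b')$ defines an action on $E'$ that does not fix $0$. Let $A'$ and $T'$ be its averaging operators, and put $w=A'0$.

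By equicontinuity, Riemann sums approximate the integrals of $b_n$ over compact sets uniformly in $n$. These integrals therefore commute with the ultralimit:
$$w=\int b'\,d\mu=\big((T-1)y_n\big)_\omega,$$
$$T'w=\iint\big(b'(gh)-b'(g)\big)\,d\mu(g)\,d\mu(h)=\big((T^2-T)y_n\big)_\omega .$$
By (1), $T'w-w=\big(T(1-T)^2v_n\big)_\omega=0$. By Lemma 1, $w=A'0$ is an invariant vector.

It follows that $0$ is harmonic for the action on $E'/(E')^{\pi'}$. By Lemma 2, this action has no invariant vectors and does not fix $0$. ∎

## 4. Harmonic points are fixed in higher rank

In this section $G$ is one of the following:

- a connected simple Lie group with finite centre and real rank at least 2;
- a group $\mathbf G(\mathbb F)$, where $\mathbb F$ is a non-Archimedean local field and $\mathbf G$ is simply connected, almost $\mathbb F$-simple and of $\mathbb F$-rank at least 2.

Such a group is compactly generated. Fix a minimal parabolic subgroup $P$. We use four classical facts. For Lie groups, see [Kn, Chapters VI–VIII] and [He, Chapter IV, §3]. For the non-Archimedean case, see [Ma, Chapter I, §§1–2] and [Ca, §§III–IV].

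**(S1)** There is a compact subgroup $K$ such that $G=KP$ and such that compactly supported $K$-bi-invariant measures commute under convolution. One takes a maximal compact subgroup, which must be special in the non-Archimedean case.

**(S2)** Let $Q\supseteq P$ be a proper parabolic subgroup, with Levi decomposition $Q=L\ltimes U$ and opposite unipotent radical $U^-$. Then $U$ and $U^-$ generate $G$. There is an element $a$ in the centre of $L$ such that, as $j\to+\infty$ and uniformly on compact sets,
$$a^{-j}ua^{j}\to1\quad(u\in U),\qquad a^{j}ua^{-j}\to1\quad(u\in U^-).$$

**(S3)** For $Q=P$, almost every $k\in K$ lies in the open Bruhat cell $U^-P$.

**(S4)** The proper parabolic subgroups containing $P$ generate $G$.

The hypothesis that the rank is at least 2, rather than 1, enters only through (S4).

For example, let $G=\mathrm{SL}_3(\mathbb R)$ and $K=\mathrm{SO}(3)$. The groups $Q$ are the upper triangular group $P$ and the two block upper triangular groups. The corresponding elements $a$ are $\mathrm{diag}(2,1,\frac12)$, $\mathrm{diag}(4,\frac12,\frac12)$ and $\mathrm{diag}(2,2,\frac14)$.

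By (S2), a continuous homomorphism $G\to\mathbb R$ vanishes on $U$ and $U^-$, and so is zero. Hence Sections 2 and 3 apply. Averaging $\varphi$ on both sides over $K$, we may choose $\mu$ to be $K$-bi-invariant. We write $dk$ for the Haar probability measure of $K$.

We view $C(G/Q)\subseteq C(G/P)$ as spaces of right-invariant continuous functions on $G$. The *Poisson transform* of $f\in C(G/P)$ is
$$\mathcal Pf(g)=\int_Kf(gk)\,dk .$$

**Lemma 3.** *The map $\mathcal P$ is injective on $C(G/P)$.*

*Proof.* Take $a$ and $U^-$ from (S2) for $Q=P$. If $k\in uP$ with $u\in U^-$, then $f(ga^jk)=f(ga^jua^{-j})\to f(g)$. By (S3) and dominated convergence, $f(g)=\lim_j\mathcal Pf(ga^j)$. ∎

**Proposition B.** *In an action of $G$ with no invariant vectors, every harmonic point is fixed.*

*Proof.* Take the harmonic point as the origin. We must show that $b(g)=g\cdot0$ vanishes for all $g$. Since $\mu$ is left $K$-invariant, $K$ fixes $0=A0$, so $K$ acts linearly. Let $C$ be the closed convex hull of the orbit $G\cdot0$.

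**Step 1: a mean value property.** For $h\in G$, the map
$$x\mapsto\int_K\int_K khk'\cdot x\,dk\,dk'$$
commutes with $A$, by (S1). It therefore fixes $0$, which is the only harmonic point by Lemma 1. So $\int_Kk\cdot y\,dk=0$ for $y=h\cdot0$, and hence for every $y\in C$. Applying $g$ gives
$$b(g)=\int_Kgk\cdot y\,dk\qquad(g\in G,\ y\in C).\tag{3}$$

**Step 2: proper parabolic subgroups almost fix points of $C$.** Let $Q=L\ltimes U$ and $a$ be as in (S2). If $\pi(a)v=v$, then
$$\|\pi(u)v-v\|=\|\pi(a^{-j}ua^j)v-v\|\qquad(u\in G,\ j\in\mathbb Z).$$
Letting $j\to\pm\infty$ shows that $v$ is invariant under $U$ and $U^-$, so $v=0$. (This is Mautner's lemma.) Thus (B2) applies to $\pi(a)$.

Put $x_n=\frac1n\sum_{j=1}^na^j\cdot0\in C$. Let $q=\ell u$ with $\ell\in L$ and $u\in U$. Since $a$ commutes with $\ell$,
$$q\cdot x_n-x_n=\frac1n\sum_{j=1}^n\pi(a)^j\,b(\ell\,a^{-j}ua^j).$$
The cocycle relation then gives
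$$\|q\cdot x_n-x_n\|\le\Big\|\frac1n\sum_{j=1}^n\pi(a)^jb(\ell)\Big\|+\frac1n\sum_{j=1}^n\|b(a^{-j}ua^j)\| .$$
The first term tends to $0$ by (B2) and the second by (S2). Both limits are uniform for $q$ in compact subsets of $Q$.

Let $z_n\in C$ be the average of $x_n$ over the compact group $K\cap Q$. Then $z_n$ is fixed by $K\cap Q$, and $\|z_n-x_n\|\to0$. Hence
$$\|q\cdot z_n-z_n\|\to0\quad\text{uniformly on compact subsets of }Q.\tag{4}$$

**Step 3: $b$ is a limit of Poisson transforms from $G/Q$.** By (S1), $G/Q=K/(K\cap Q)$. So the formula
$$\Phi_n(kq)=k\cdot z_n=\pi(k)z_n\qquad(k\in K,\ q\in Q)$$
defines a continuous right $Q$-invariant map $\Phi_n\colon G\to E$.

Fix $g\in G$. For $k\in K$, write $gk=k'q$ with $k'\in K$ and $q$ in the compact set $Q\cap KgK$. Then
$$\|gk\cdot z_n-\Phi_n(gk)\|=\|k'q\cdot z_n-k'\cdot z_n\|=\|q\cdot z_n-z_n\| .$$
By (4), this tends to $0$ uniformly in $k$. Taking $y=z_n$ in (3), we obtain
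$$b(g)=\lim_{n\to\infty}\int_K\Phi_n(gk)\,dk.\tag{5}$$

**Step 4: comparing the parabolic subgroups.** Let $\lambda\in E^*$ be *$K$-finite*, meaning that the functionals $\lambda\circ\pi(k)$, $k\in K$, span a finite-dimensional space. Then the functions $k\mapsto\lambda(\pi(k)v)$, $v\in E$, form a finite-dimensional space of functions on $K$.

The restriction of $\lambda\circ\Phi_n$ to $K$ is such a function, and an element of $C(G/Q)$ is determined by its restriction to $K$. So the functions $\lambda\circ\Phi_n$ span a finite-dimensional subspace $W\subseteq C(G/Q)$. The space $\mathcal PW$ is finite-dimensional, hence closed under pointwise limits. By (5),
$$\lambda\circ b=\mathcal Pf_Q\qquad\text{for some }f_Q\in C(G/Q).$$

This holds for every proper parabolic subgroup $Q\supseteq P$, and the left side does not depend on $Q$. By Lemma 3, all the $f_Q$ are the same function. That function is right invariant under every $Q$, so it is constant by (S4). Hence $\lambda\circ b$ is constant, equal to $\lambda(b(1))=0$.

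Finally, $K$-finite functionals separate the points of $E$. Indeed, let $v\ne0$ and choose $\eta\in E^*$ with $\eta(v)\neq0$. By the Peter–Weyl theorem, some matrix coefficient $c$ of a finite-dimensional real representation of $K$ satisfies $\int_Kc(k)\,\eta(\pi(k)v)\,dk\ne0$. The functional $x\mapsto\int_Kc(k)\,\eta(\pi(k)x)\,dk$ is $K$-finite and does not vanish at $v$. Therefore $b=0$. ∎

Propositions A and B together show that **the groups of this section have $\mathrm F_{uc}$.**

## 5. Proof of the Theorem

Only standard reductions remain; compare [BFGM].

**Super-reflexive spaces.** Consider an affine isometric action on a space with an equivalent uniformly convex norm $|\cdot|$. The norm $\sup_g|\pi(g)v|$ is equivalent, invariant and uniformly convex [BFGM, §2]. So it suffices to prove $\mathrm F_{uc}$ for the groups in the Theorem.

**Higher rank groups.** Property $\mathrm F_{uc}$ has two permanence properties.

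1. It passes from $G_1$ and $G_2$ to $G_1\times G_2$. Indeed, the $G_1$-fixed points form a nonempty closed affine subspace on which $G_2$ acts.
2. It passes from $H$ to $G$ if there is a continuous homomorphism $H\to G$ with cocompact image. Indeed, an $H$-fixed point has a bounded $G$-orbit, and the circumcentre of this orbit is fixed by $G$.

Let $\mathbf G(\mathbb F)$ be a factor of a higher rank group. If $\mathbb F$ is Archimedean, the identity component of $\mathbf G(\mathbb F)$ has finite index and is a Lie group as in Section 4. Otherwise, let $\widetilde{\mathbf G}$ be the simply connected cover of $\mathbf G$. Then $\widetilde{\mathbf G}(\mathbb F)$ is as in Section 4, and its image in $\mathbf G(\mathbb F)$ is cocompact [Ma, I.1.5 and I.2.3]. By the two permanence properties, every higher rank group has $\mathrm F_{uc}$.

**Lattices.** A lattice $\Gamma<G$ has a finite index subgroup that is a product of irreducible lattices in subproducts of $G$. By the permanence properties we may assume that $\Gamma$ is irreducible.

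We use Shalom's integrability theorem [Sh, §2]; see also [BFGM, §8], and [LS1, Proposition 7.1] for nonlinear Lie groups. It states that $\Gamma$, which is finitely generated, has a Borel fundamental domain $\Omega\subseteq G$ such that
$$\int_\Omega|\chi(gx)|^2\,dx<\infty\qquad\text{for all }g\in G.\tag{6}$$
Here $\chi(g)\in\Gamma$ is defined by $g\in\Omega\chi(g)$, and $|\cdot|$ is a word length on $\Gamma$. For cocompact lattices, any relatively compact $\Omega$ will do.

Let $\Gamma$ act on $E$. Consider the measurable maps $\psi\colon G\to E$, modulo null sets, such that
$$\psi(g\gamma)=\gamma^{-1}\cdot\psi(g)\quad(\gamma\in\Gamma),\qquad\int_\Omega\|\psi\|^2<\infty .$$
Restriction to $\Omega$ identifies this affine space with the uniformly convex space $L^2(\Omega;E)$. Since $\|\gamma\cdot0\|=O(|\gamma|)$, condition (6) shows that left translation by $G$ preserves it. This gives the induced action of $G$, which is continuous, affine and isometric [BFGM, §8].

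Since $G$ has $\mathrm F_{uc}$, some $\psi$ is invariant under all left translations. It is then almost everywhere constant, and its value is fixed by $\Gamma$. This proves the Theorem. ∎

**Remark (infinite centre).** The method also gives the extension to infinite centre announced in [LS2]. Let $G$ be a connected simple Lie group of real rank at least 2, with arbitrary centre $Z$. Suppose that $G$ fails $\mathrm F_{uc}$, and let $x$ be the harmonic, non-fixed point given by Proposition A.

The centre commutes with $A$, so it fixes $x$ by Lemma 1. Thus $G/Z$ acts on the nonempty closed affine subspace of $Z$-fixed points, and it has a fixed point there by the Theorem. That point is harmonic, so it equals $x$, a contradiction. Lattices in $G$ satisfy (6) by [LS1, Proposition 7.1], so they have $\mathrm F_{uc}$ as well.
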